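\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem*{main}{Main Theorem}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\SB}{\mathcal{S}}
\newcommand{\EE}{\mathbb{E}}
\numberwithin{equation}{section}

\begin{document}

\title[A second gap for critical exponents]{A Second Gap for Critical Exponents in $\Sp(n+1,1)$ and Rigidity of Spherical Qc Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Corlette's gap theorem, no discrete subgroup of $\Sp(n+1,1)$ has critical exponent in $(4n+4,4n+6)$, and only lattices have exponent $4n+6$. We prove that for $n\geq 24$ there is a second gap, which again ends at a rigid value. No discrete subgroup has critical exponent in $[4n+1,4n+2)$, and the exponent is $4n+2$ if and only if the group is conjugate to a lattice in $\Sp(n,1)\times\Sp(1)$. No finiteness or topological hypothesis is made. As a corollary, a spherical qc manifold uniformized by a convex cocompact group whose limit set has Hausdorff dimension $4n+2$ is an $S^3$-bundle over a compact quaternionic hyperbolic manifold.
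\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The boundaries of the real, complex and quaternionic hyperbolic spaces carry a conformal, a CR and a quaternionic contact (qc) structure, respectively. A torsion-free convex cocompact group $\Gamma$, with limit set $\Lambda(\Gamma)$ and domain of discontinuity $\Omega(\Gamma)$, gives a compact manifold $\Omega(\Gamma)/\Gamma$ modelled on this structure. Shi and Wang \cite{SW} developed the quaternionic case and named the classification of these spherical qc manifolds as a basic problem. The invariant that governs their theory is the \emph{critical exponent}
$$\delta(\Gamma)=\inf\Big\{s>0;\ \sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}<\infty\Big\}$$
of $\Gamma\subset\Sp(n+1,1)$. Here the quaternionic hyperbolic metric has sectional curvature in $[-4,-1]$, so $\delta(\Gamma)$ is the same number as in \cite{SW}, and it is at most $Q=4n+6$. For a convex cocompact group it is the Hausdorff dimension of $\Lambda(\Gamma)$ in the Carnot--Carath\'eodory metric \cite{C1}, and the qc Yamabe invariant of $\Omega(\Gamma)/\Gamma$ has the sign of $2n+2-\delta(\Gamma)$ \cite{SW}. We ask which numbers occur as critical exponents, and when the exponent forces the structure of the group.

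The fundamental result is the gap theorem of Corlette \cite[Theorem 4.4]{C1}, which rests on work of Kostant \cite{Ko}: a lattice has $\delta=4n+6$, and every other discrete subgroup has $\delta\leq 4n+4$. There is no such gap in real hyperbolic $3$-space, nor in complex hyperbolic space of dimension $2$ or $3$ (cf. Dey--Liu \cite{DL}). A lattice in the stabilizer $\Sp(n,1)\times\Sp(1)$ of a quaternionic hyperplane has $\delta=4n+2$. Corlette \cite[Theorem 6.1]{C1} found groups of infinite covolume with $\delta>4n+2$, and such groups are Zariski dense (cf. Skenderi \cite{Sk}). One might expect the exponents of groups of infinite covolume to fill an interval. They do not.

\begin{main}
Let $n\geq24$ and let $\Gamma$ be any discrete subgroup of $\Sp(n+1,1)$. Then

\noindent 1. $\delta(\Gamma)$ does not belong to $[4n+1,4n+2)$.

\noindent 2. $\delta(\Gamma)=4n+2$ if and only if $\Gamma$ is conjugate to a lattice in $\Sp(n,1)\times\Sp(1)$.

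\noindent Given $\varepsilon>0$, the number $4n+1$ can be replaced by $4n+\frac23+\varepsilon$ for all large $n$.
\end{main}

The rigidity theorems of Bowen \cite{Bo}, Bourdon \cite{Bou} and Kapovich \cite{Ka} recognize a round limit set by equality in a lower bound for $\delta$, and that bound comes from a hypothesis on the topology of the group. Here the value of $\delta$ is the only hypothesis, and it is not an extreme value. We do not claim that the length of the gap or the bound $n\geq24$ is optimal, and we do not classify the groups with $\delta>4n+2$.

In Section 2 we introduce the bundle $\SB$ of trace-free quaternionic Hermitian endomorphisms of the tangent bundle. The proof compares the spectrum of the Casimir operator $\CC$ on $\SB$ with the bottom $\lambda$ of the spectrum on functions. From now on we write $m=n+1$.

In Section 3 we show that $8m$ is the only possible point of the spectrum on $\SB$ below $\min\{\lambda,16m-16\}$. It corresponds to an isolated representation in the unitary dual, which was classified by Baldoni Silva \cite{BS}. We give a short direct proof, using the operators of the quaternionic complexes of Salamon \cite{Sa} and Baston \cite{Ba}.

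Unitarity alone cannot produce a second gap, because spherical complementary series exist for all the exponents in question. The new step is in Section 4, and it uses the positivity of the ground state $f$. We test $\CC$ on the $\SB$-component of $f\nabla^2\log f$. When $\delta\geq4n+1$, this forces spectrum below $\min\{\lambda,16m-16\}$, so $8m$ must be an eigenvalue. One ingredient is a weighted form of Corlette's Bochner formula (\cite{C2}; cf. also \cite{KLZ}). When $f$ is the total mass of a Patterson--Sullivan density, $\nabla^2\log f$ contains the interior counterpart of the covariance matrix that gives the curvature of Nayatani's metric in \cite{N} and \cite[Section 6]{SW}. The same Hessian controls the natural flow of Connell, McReynolds and Wang \cite{CMW}.

In Section 5 we prove that the eigenvalue $8m$ forces $\delta\geq4n+2$. By theorems of Roblin \cite{R} and Winter \cite{W}, the inequality is strict for Zariski dense groups. In Section 6 we deduce the Main Theorem and apply it to spherical qc manifolds. The Appendix contains the commutator calculations for Section 3.

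\section{Quaternionic hyperbolic manifolds}
\subsection{Hermitian endomorphisms}
Let $G=\Sp(m,1)$, $K=\Sp(m)\times\Sp(1)$ and $X=G/K$, where $m\geq4$. Thus $\dim X=4m$ and $Q=4m+2$. For a discrete subgroup $\Gamma$ put $M=\Gamma\backslash X$. Torsion is allowed: sections over $M$ are $\Gamma$-invariant sections over $X$, and they are integrated over a fundamental domain.

Let $I_1,I_2,I_3$ be a local frame of the quaternionic structure, and let $I_0={\rm id}$. The curvature of $X$ is
\begin{equation}\label{curv}
R(U,V)W=2\sum_{s=1}^3\langle I_sU,V\rangle I_sW+\sum_{\mu=0}^3\big(\langle I_\mu U,W\rangle I_\mu V-\langle I_\mu V,W\rangle I_\mu U\big).
\end{equation}
Hence ${\rm Ric}=-(4m+8)$, and $\sum_iR(v_i,I_sv_i)=8mI_s$ for an orthonormal frame $\{v_i\}$. For a symmetric endomorphism $S$ put
$$S^\sharp=\sum_{\mu=0}^3I_\mu^{-1}SI_\mu,\qquad S^\circ=S^\sharp-\frac{\tr S}{m}\,{\rm id}.$$
Both operations are parallel. The second takes values in the bundle $\SB$ of trace-free symmetric endomorphisms that commute with the $I_s$, and
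\begin{equation}\label{inner}
\langle S^\circ,T^\circ\rangle=4\langle S^\sharp,T\rangle-\frac4m\tr S\,\tr T.
\end{equation}

\begin{lem}\label{div}
Let $u$ be a smooth function, $x=\nabla u$ and $h=\nabla^2u$. Then
$$\dv h=\nabla\tr h-(4m+8)x,\qquad \dv h^\sharp=\nabla\tr h+8(m-1)x.$$
\end{lem}
\begin{proof}
We have $(\nabla_Uh)V-(\nabla_Vh)U=R(U,V)x$. Its trace is the first formula. Since $I_s$ is skew, it also gives
$$\sum_i\langle(\nabla_{v_i}h)I_sv_i,I_sV\rangle=\frac12\sum_i\langle R(v_i,I_sv_i)x,I_sV\rangle=4m\langle x,V\rangle.$$
So $\dv h^\sharp=\dv h+12m\,x$.
\end{proof}

\subsection{The Casimir operator}
Let $E=\mathbb C^{2m}$ and $H=\mathbb C^2$ be the standard representations of $\Sp(m)$ and $\Sp(1)$, and let $\Lambda^p_0E$ be the primitive part of $\Lambda^pE$. The complexifications of $TX$ and $\SB$ are associated with $E\otimes H$ and $\Lambda^2_0E$. We normalize the Casimir operator $\CC$ so that it equals $\nabla^*\nabla$ on functions. It commutes with all $G$-invariant differential operators between homogeneous bundles. On the bundle associated with $\Lambda^p_0E\otimes S^jH$,
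\begin{equation}\label{cas}
\nabla^*\nabla=\CC+2p(2m+2-p)+2j(j+2)
\end{equation}
(cf. the Appendix). In particular $\nabla^*\nabla=\CC+8m$ on $\SB$.

Let $\lambda=\lambda(\Gamma)$ be the bottom of the spectrum of $\nabla^*\nabla$ on $L^2(M)$, and write $\delta=\delta(\Gamma)$. The Elstrodt--Patterson--Sullivan--Corlette formula (cf. \cite{C1}, \cite{L}) is
\begin{equation}\label{EPS}
\lambda=\delta(Q-\delta)\quad\text{if }\delta\geq Q/2,\qquad \lambda=Q^2/4\quad\text{if }\delta\leq Q/2.
\end{equation}
It is proved by summing the Green function of $X$ over $\Gamma$, and so it is not affected by torsion.

\section{The low spectrum on Hermitian endomorphisms}
Let $\pi$ be the space of $K$-finite vectors of an irreducible unitary representation of $G$. Then $\CC$ acts on $\pi$ as a real number $C$. Put $\mathcal A^p=(\pi\otimes\Lambda^pE)^{\Sp(m)}$. The group $\Sp(1)$ acts on $\mathcal A^p$. We say that an element has \emph{type} $(p,j,w)$ if it is primitive of degree $p$, lies in the $S^jH$-isotypic part, and has weight $w$. Let $N$ be the lowering operator of $\mathfrak{sp}(1)\otimes\mathbb C$, so that $\|Nv\|^2=j\|v\|^2$ for a highest weight vector $v$ of weight $j$. Let $\omega\in\Lambda^2E$ be the symplectic form and $\omega^*$ the adjoint of $\omega\wedge$. For a primitive $2$-form $\Psi$ we have $\|\omega\wedge\Psi\|^2=(m-2)\|\Psi\|^2$.

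\begin{lem}\label{ops}
There are operators $\partial_\pm:\mathcal A^p\to\mathcal A^{p+1}$ which transform under $\Sp(1)$ as vectors of weight $\pm1$ in $H$, with $[N,\partial_+]=\partial_-$, and which have the following properties.

\noindent (i) On elements of type $(p,j,w)$,
$$\partial_\pm\partial_\pm^*+\partial_\pm^*\partial_\pm=\frac C2-p(2m+2-p)+j(j+2)\pm2(m-p)w.$$

\noindent (ii) The operators $\partial_a^*\partial_b^*+\partial_b^*\partial_a^*$ and $\partial_+^*\partial_-+\partial_-\partial_+^*$ vanish on $\Sp(1)$-invariant elements.

\noindent (iii) $[\omega^*,\partial_+]=\partial_-^*$ and $[\omega^*,\partial_-]=-\partial_+^*$.
\end{lem}
The proof is in the Appendix.

\begin{prop}\label{rep}
Suppose that $\pi$ contains the $K$-type $\Lambda^2_0E$ and has no nonzero $K$-fixed vector. Then $C=8m$ or $C\geq16m-16$.
\end{prop}
\begin{proof}
Let $\Psi$ be a unit element of type $(2,0,0)$. By (ii), $\partial_a^*\partial_b^*\Psi$ is skew in $a,b$. It is therefore a $K$-fixed vector, and so it vanishes.

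Suppose first that $V=\partial_-^*\Psi$ is not zero. It has type $(1,1,1)$, and $NV=\pm\partial_+^*\Psi$ has type $(1,1,-1)$ and the same norm. Both are annihilated by $\partial_\pm^*$. So (i) gives
$$\|\partial_+V\|^2=\frac C2\|V\|^2,\qquad \|\partial_-V\|^2=\|\partial_+NV\|^2=\Big(\frac C2-4m+4\Big)\|V\|^2.$$
Now $\partial_+V$ is a highest weight vector of weight $2$. Hence
$$C\|V\|^2=\|N\partial_+V\|^2=\|\partial_-V+\partial_+NV\|^2\leq(2C-16m+16)\|V\|^2,$$
that is, $C\geq16m-16$.

Now suppose that $V=0$, so that $\partial_\pm^*\Psi=0$. By (i), $\partial_-^*\partial_-\Psi=\kappa\Psi$, where $\kappa=C/2-4m\geq0$. If $\kappa=0$, then $C=8m$. Let $\kappa>0$. By (iii) the element $\partial_-\Psi$ is primitive, so it has type $(3,1,-1)$. By (ii) it is annihilated by $\partial_+^*$. For $\chi=\partial_+\partial_-\Psi$, (i) and (iii) give
$$\|\chi\|^2=(\kappa-4m+12)\kappa,\qquad \omega^*\chi=\kappa\Psi.$$
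Therefore
$$\kappa^2=|\langle\chi,\omega\wedge\Psi\rangle|^2\leq(m-2)\big(\kappa-4(m-3)\big)\kappa.$$
As $m>3$, this says $\kappa\geq4(m-2)$, which is $C\geq16m-16$.
\end{proof}

\begin{cor}\label{spec}
If the spectrum of $\CC$ on $L^2(M;\SB)$ contains a point smaller than $\min\{\lambda,16m-16\}$, then $8m$ is an eigenvalue of $\CC$ on $L^2(M;\SB)$.
\end{cor}
\begin{proof}
The complexification of $L^2(M;\SB)$ is $(L^2(\Gamma\backslash G)\otimes\Lambda^2_0E)^K$. Decompose $L^2(\Gamma\backslash G)$ as a direct integral of irreducible representations. Almost every component with a $K$-fixed vector has $C\geq\lambda$. By Proposition \ref{rep}, the spectrum below $\min\{\lambda,16m-16\}$ is contained in $\{8m\}$. An isolated point of the spectrum of a self-adjoint operator is an eigenvalue.
\end{proof}

\section{A test section built from the ground state}
\subsection{Integral identities}
The number $\lambda$ need not be an eigenvalue, so we use approximate ground states.

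\begin{lem}\label{ground}
For $0<\epsilon<1$ there are smooth functions $f>0$ and $\ell$ on $M$ such that $\int_Mf^2=1$, $\nabla^*\nabla f=\ell f$, and
$$|\ell-\lambda|+|\nabla\ell|+|\nabla^2\ell|\leq c\,\epsilon,\qquad |\nabla^jf|\leq cf\quad(j\leq4),$$
where $c$ depends only on $m$.
\end{lem}
\begin{proof}
Choose a compactly supported function with Rayleigh quotient less than $\lambda+\epsilon$. Convolve the indicator of a large compact set with a fixed smooth, compactly supported radial probability kernel on $X$. This gives a compactly supported $\zeta:M\to[0,1]$ which equals $1$ on the support of the chosen function, and whose derivatives are bounded in terms of $m$ and their order.

The essential spectrum of $\nabla^*\nabla-\epsilon\zeta$ lies in $[\lambda,\infty)$, and the bottom $\lambda'$ of its spectrum lies in $[\lambda-\epsilon,\lambda)$. So $\lambda'$ has a positive normalized eigenfunction $f$. Take $\ell=\lambda'+\epsilon\zeta$. The bounds for $\nabla^jf$ follow from the Harnack inequality and the Schauder estimates on unit balls of $X$.
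\end{proof}

We write $\EE[\varphi]=\int_M\varphi f^2$, and we use $\approx$ for equality up to $O(\epsilon)$. Put
$$x=\nabla\log f,\qquad h=\nabla^2\log f,\qquad\rho=|x|^2,$$
so that $\tr h=-\ell-\rho$ and $\nabla\rho=2hx$. Define $\alpha$ and $\beta$ by
$$\rho\alpha=\langle hx,x\rangle,\qquad\rho\beta=\sum_{s=1}^3\langle hI_sx,I_sx\rangle,$$
with $\alpha=\beta=0$ where $x=0$. The operator $L=-\nabla^*\nabla+2\nabla_x$ is symmetric with respect to $f^2\,dV$, and $\nabla^*\nabla(f\sigma)=f(\ell-L)\sigma$ for every tensor $\sigma$. By Lemma \ref{div},
\begin{equation}\label{Lx}
Lx=\dv h+2hx=-(4m+8)x-\nabla\ell.
\end{equation}
The tensors $x$ and $h$ are bounded together with their first two derivatives. Since $f\in L^2$ and $M$ is complete, all the integrations by parts below are justified.

\begin{lem}\label{ident}
We have
\begin{align}
\EE[\rho]&\approx\lambda,\qquad \EE[\rho^2]\approx\lambda^2-2\EE[\rho\alpha],\label{i1}\\
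\EE[\rho|h|^2]&\approx(4m+8)\EE[\rho^2]-2\EE[|hx|^2],\label{i2}\\
\EE[\langle h,h^\sharp\rangle]&\approx-2\EE[\rho\beta]-8(m-1)\lambda.\label{i3}
\end{align}
\end{lem}
\begin{proof}
For (\ref{i1}), integrate
$$f^{-2}\dv(f^2x)=\rho-\ell,\qquad f^{-2}\dv(f^2\rho x)=\rho(\rho-\ell)+2\rho\alpha.$$
By (\ref{Lx}), $\frac12L\rho\approx|h|^2-(4m+8)\rho$. Multiply by $\rho$ and use $\EE[\rho L\rho]=-4\EE[|hx|^2]$ to get (\ref{i2}). Finally, $\langle\nabla\tr h,x\rangle\approx-2\rho\alpha$ and $\langle h^\sharp x,x\rangle=\rho(\alpha+\beta)$. So Lemma \ref{div} gives
$$f^{-2}\dv(f^2h^\sharp x)\approx\langle h,h^\sharp\rangle+8(m-1)\rho+2\rho\beta,$$
and (\ref{i3}) follows.
\end{proof}

\subsection{An upper bound for the bottom of the spectrum on $\SB$}
For real $\eta$ define
\begin{equation}\label{F}
F(\lambda,\eta)=8(m-1)\eta-\frac32\eta^2-\Big(24-\frac{4\eta}m\Big)\lambda-\frac12\Big(24-\frac\eta m\Big)^2.
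\end{equation}

\begin{prop}\label{key}
If $\lambda>0$ and $F(\lambda,\eta)>0$, then the spectrum of $\CC$ on $L^2(M;\SB)$ contains a point smaller than $\lambda-\eta$.
\end{prop}
\begin{proof}
Consider the quadratic form $q(\sigma)=\int_M\langle(\lambda-\CC)\sigma,\sigma\rangle$ and the sections
$$B=h^\circ,\qquad Z=(x\otimes x)^\circ$$
of $\SB$. It suffices to show that $q(fB)>\eta\,\EE[|B|^2]$ for small $\epsilon$.

We have $fB+fZ=(\nabla^2f)^\circ$ and $\CC(\nabla^2f)^\circ=(\nabla^2(\ell f))^\circ$. Hence $(\lambda-\CC)(fB+fZ)$ is $O(\epsilon)$ in $L^2$, and so
\begin{equation}\label{swap}
q(fB)\approx q(fZ)\approx\EE[\langle(L+8m)Z,Z\rangle].
\end{equation}
The right side can be computed without third derivatives of $f$. Indeed (\ref{Lx}) gives $L(x\otimes x)\approx-(8m+16)\,x\otimes x+2h^2$, so
$$(L+8m)Z\approx-16Z+2(h^2)^\circ.$$
By (\ref{inner}),
$$|Z|^2=4\Big(1-\frac1m\Big)\rho^2,\qquad\langle(h^2)^\circ,Z\rangle=4\sum_{\mu=0}^3|hI_\mu x|^2-\frac4m\rho|h|^2.$$
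We substitute these in (\ref{swap}) and eliminate $\EE[\rho|h|^2]$ by (\ref{i2}). The result is
\begin{equation}\label{gain}
q(fB)\approx8\sum_{\mu=0}^3\EE[|hI_\mu x|^2]+\frac{16}m\EE[|hx|^2]-96\,\EE[\rho^2].
\end{equation}

Put $a=-\EE[\rho\alpha]/\lambda$ and $b=-\EE[\rho\beta]/\lambda$. These numbers stay bounded as $\epsilon\to0$, and $\EE[\rho^2]\approx\lambda(\lambda+2a)$ by (\ref{i1}). Pointwise, $\sum_\mu|hI_\mu x|^2\geq\rho(\alpha^2+\beta^2/3)$. So (\ref{gain}) and the Cauchy--Schwarz inequality yield
$$\frac{q(fB)}{4\lambda}\geq2a^2+\frac23b^2-24(\lambda+2a)-O(\epsilon).$$
On the other hand $|B|^2=4\langle h,h^\sharp\rangle-\frac4m(\ell+\rho)^2$ by (\ref{inner}). Then (\ref{i1}) and (\ref{i3}) give
$$\frac{\EE[|B|^2]}{4\lambda}\approx2b-8(m-1)-\frac{4\lambda+2a}m.$$
Consequently, up to $O(\epsilon)$, the quantity $\big(q(fB)-\eta\,\EE[|B|^2]\big)/4\lambda$ is at least
$$\Big[2a^2-2\Big(24-\frac\eta m\Big)a\Big]+\Big[\frac23b^2-2\eta b\Big]+8(m-1)\eta-\Big(24-\frac{4\eta}m\Big)\lambda.$$
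The minimum of this expression over $a$ and $b$ is $F(\lambda,\eta)>0$.
\end{proof}

\section{The eigenvalue $8m$ and the critical exponent}
\subsection{Decay of a matrix coefficient}
Let $\{a_r\}\subset G$ be the group of transvections along a unit speed geodesic through the base point. Its centralizer in $K$ is $K_0\cong\Sp(m-1)\times\Sp(1)$, where the second factor is embedded diagonally. Under $K_0$ we have $E=E'\oplus\mathbb C^2$ and
$$\Lambda^2_0E=V_0\oplus V_1\oplus V_2,\qquad V_0=\mathbb C,\quad V_1=E'\otimes\mathbb C^2,\quad V_2=\Lambda^2_0E'.$$
These are inequivalent irreducible representations. In the normalization of (\ref{cas}), the Casimir operator of $K_0$ acts on them by
$$\nu_0=0,\qquad\nu_1=2(2m-1)+3,\qquad\nu_2=8(m-1).$$

We regard sections of $\SB$ as $K$-equivariant maps $\Gamma\backslash G\to\Lambda^2_0E$, and we write $\Psi=\Psi_0+\Psi_1+\Psi_2$ accordingly. Let $\varphi_\lambda$ be the spherical function of $X$ with eigenvalue $\lambda$. Averaging over spheres of radius $r$ has norm $\varphi_\lambda(r)$ on $L^2(M)$, because $|\varphi_{\lambda'}|\leq\varphi_\lambda$ for $\lambda'\geq\lambda$. So for $\Psi,\Psi'\in L^2(M;\SB)$,
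\begin{equation}\label{major}
\int_{\Gamma\backslash G}|\Psi(ga_r)|\,|\Psi'(g)|\,dg\leq\varphi_\lambda(r)\|\Psi\|\|\Psi'\|.
\end{equation}
By (\ref{EPS}), $\varphi_\lambda(r)=O(e^{(\delta-Q)r})$ if $\delta>Q/2$, and $\varphi_\lambda(r)=O(re^{-Qr/2})$ otherwise.

\begin{prop}\label{decay}
Let $\Psi\in L^2(M;\SB)$ be nonzero with $\CC\Psi=8m\Psi$. Then $\delta\geq Q-4$. If $\delta=Q-4$, then
\begin{equation}\label{limit}
\lim_{r\to\infty}e^{4r}\int_{\Gamma\backslash G}\langle\Psi_2(ga_r),\Psi_2(g)\rangle\,dg\neq0.
\end{equation}
\end{prop}
\begin{proof}
The function $\Phi(g')=\int\Psi(gg')\otimes\Psi(g)^*\,dg$ on $G$ takes values in ${\rm End}(\Lambda^2_0E)$. It is nonzero, it is $K$-equivariant on both sides, and $\CC\Phi=8m\Phi$. By Schur's lemma $\Phi(a_r)$ acts on $V_i$ as a scalar $c_i(r)$. By the formula for the radial part of the Casimir operator (cf. \cite[Chapter VIII]{Kn}), $c=(c_0,c_1,c_2)$ solves a linear system
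$$c_i''+Qc_i'+(8m+\nu_i)c_i=\sum_j\big(p_{ij}c_j+p'_{ij}c_j'\big),\qquad r>0,$$
whose coefficients $p_{ij},p'_{ij}$ are $O(e^{-r})$ as $r\to\infty$. The unperturbed $i$-th equation has the solutions $e^{-sr}$ with $s(Q-s)=8m+\nu_i$. The right sides are $8m$, $12m+1$ and $16m-8$. So the exponents are $s_i$ and $Q-s_i$, where
$$s_0=2,\qquad3<s_1<4,\qquad s_2=4.$$
These six numbers are distinct and the perturbation is integrable. By Levinson's theorem (cf. \cite[Chapter 3, Theorem 8.1]{CL}), there is one of them, say $s$, such that $e^{sr}c(r)$ converges to a nonzero multiple of the corresponding coordinate vector.

Suppose that $s>Q/2$. Then for a suitable $v$, the map $g'\mapsto\Phi(g')v$ is a nonzero square integrable section over $X$ on which $\nabla^*\nabla=16m$. This contradicts Kato's inequality, since the bottom of the spectrum of $X$ is $(2m+1)^2>16m$. Hence $s\in\{s_0,s_1,s_2\}$.

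Now (\ref{major}) gives $\delta>Q/2$ and $Q-\delta\leq s\leq4$. If $\delta=Q-4$, then $s=s_2$, which is (\ref{limit}).
\end{proof}

\subsection{Zariski dense groups}
Let $\Gamma$ be torsion-free and Zariski dense. Then its length spectrum is not arithmetic \cite{Be}, and the following two facts are known.

(R) If the Bowen--Margulis--Sullivan measure of $\Gamma$ is infinite, then $\#\{\gamma;\,d(o,\gamma o)\leq r\}=o(e^{\delta r})$ (Roblin \cite[Theorem 4.1.1]{R}).

(W) If this measure has finite mass $\mathfrak m$, then for $\psi,\psi'\in C_c(\Gamma\backslash G)$,
$$\lim_{r\to\infty}e^{(Q-\delta)r}\int_{\Gamma\backslash G}\psi(ga_r)\psi'(g)\,dg=\mathfrak m^{-1}\,m^{\rm BR}(\psi)\,m^{\rm BR}_*(\psi')$$
(Winter \cite{W}). The Burger--Roblin measures $m^{\rm BR}$ and $m^{\rm BR}_*$ are right $K_0$-invariant Radon measures.

\begin{prop}\label{dense}
If $\Gamma$ is torsion-free and Zariski dense, and $8m$ is an eigenvalue of $\CC$ on $L^2(M;\SB)$, then $\delta>Q-4$.
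\end{prop}
\begin{proof}
Otherwise $\delta=Q-4$ by Proposition \ref{decay}. We claim that the limit in (\ref{limit}) is then zero for every $\Psi\in L^2(M;\SB)$, which is a contradiction. By (\ref{major}) the quadratic forms in (\ref{limit}) are uniformly bounded on $L^2$. So we may assume that $\Psi$ is continuous with compact support.

In case (W), note that $V_2$ has no $K_0$-fixed vector. So each coordinate of $\Psi_2$ has zero average along the $K_0$-orbits, and its Burger--Roblin integrals vanish.

In case (R), note that a ball of fixed radius contains a fraction $O(e^{-Qr})$ of a sphere of radius $r$. So the integral is at most $ce^{-Qr}\#\{\gamma;\,d(o,\gamma o)\leq r+c\}$ in absolute value, for some constant $c$. This is $o(e^{-4r})$.
\end{proof}

\section{The second gap and rigidity of spherical qc manifolds}
We return to the index $n=m-1$. The Main Theorem consists of the next two theorems.

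\begin{thm}\label{gap}
Let $n\geq24$ and let $\Gamma\subset\Sp(n+1,1)$ be a discrete subgroup which is not a lattice. The following are equivalent:

\noindent (i) $\delta(\Gamma)\geq4n+1$;

\noindent (ii) $8m$ is an eigenvalue of $\CC$ on $L^2(M;\SB)$;

\noindent (iii) $\delta(\Gamma)\geq4n+2$.

\noindent Given $\varepsilon>0$, there is $n(\varepsilon)$ such that for $n\geq n(\varepsilon)$ they are also equivalent to $\delta(\Gamma)\geq4n+\frac23+\varepsilon$.
\end{thm}
\begin{proof}
Proposition \ref{decay} shows that (ii) implies (iii), and (iii) implies (i). Assume (i), that is, $\delta\geq Q-5$. By Corlette's theorem and (\ref{EPS}),
$$0<\lambda\leq5(Q-5)=20m-15.$$
Take $\eta=4m+1$ in (\ref{F}). Then
\begin{align*}
F(\lambda,\eta)&\geq(4m+1)\Big(2m-\frac{19}2\Big)-\Big(8-\frac4m\Big)(20m-15)-200\\
&=8m^2-196m-\frac{19}2-\frac{60}m,
\end{align*}
which is positive for $m\geq25$. By Proposition \ref{key}, the spectrum of $\CC$ on $L^2(M;\SB)$ has a point below $\lambda-\eta\leq\min\{\lambda,16m-16\}$. So (ii) holds by Corollary \ref{spec}.

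For the last statement we may assume $\varepsilon<\frac13$. If $\delta\geq Q-\frac{16}3+\varepsilon$, then $0<\lambda\leq4m(\frac{16}3-\varepsilon)$. Take $\eta=4m(\frac43-\frac\varepsilon2)$. Then
$$\lambda-\eta\leq16m-2\varepsilon m,\qquad F(\lambda,\eta)=3\varepsilon m\eta+O(m),$$
uniformly in $\lambda$. For large $m$ we conclude as before.
\end{proof}

\begin{thm}\label{rigid}
Let $n\geq24$. A discrete subgroup $\Gamma$ of $\Sp(n+1,1)$ has $\delta(\Gamma)=4n+2$ if and only if it is conjugate to a lattice in $\Sp(n,1)\times\Sp(1)$.
\end{thm}
\begin{proof}
The exponent of such a lattice is the volume entropy $4n+2$ of the hyperplane that it preserves. Conversely, let $\delta(\Gamma)=4n+2$.

Suppose first that $\Gamma$ is torsion-free. By Theorem \ref{gap} and Proposition \ref{dense}, it is not Zariski dense. It is not elementary, because elementary groups have $\delta\leq Q/2$. So it preserves a proper totally geodesic subspace $Y\subset X$ (cf. \cite{CG}), and $\delta(\Gamma)$ is at most the volume entropy of $Y$. This entropy is $4j+2$, $2j$ or $j-1$ if $Y$ is a quaternionic, complex or real hyperbolic subspace of dimension $j\leq n+1$ over its field. The remaining subspaces lie in a quaternionic line and have entropy at most $6$. Hence $Y$ is a quaternionic hyperplane, and $\delta(\Gamma)$ equals its entropy. By Corlette's theorem for $\Sp(n,1)$, the group $\Gamma$ is a lattice in the stabilizer of $Y$.

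In general, write $\Gamma$ as an increasing union of finitely generated subgroups $\Gamma_j$. A function on $M$ supported in the image of a ball $D\subset X$ lifts to $\Gamma_j\backslash X$ with the same Rayleigh quotient, as soon as $\Gamma_j$ contains all $\gamma$ with $\gamma D\cap D\neq\emptyset$. So $\delta(\Gamma_j)$ increases to $4n+2$ by (\ref{EPS}), and it equals $4n+2$ for large $j$ by Theorem \ref{gap}. By Selberg's lemma and the first case, a subgroup of finite index in $\Gamma_j$ is a lattice in the stabilizer of a hyperplane $Y_j$. The spheres $\partial Y_j=\Lambda(\Gamma_j)$ increase with $j$, so they all coincide. Thus $\Gamma$ is a discrete subgroup of the stabilizer of a hyperplane and contains a lattice of it. It is therefore a lattice in that stabilizer.
\end{proof}

\begin{cor}
Let $n\geq24$, and let $\Omega(\Gamma)/\Gamma$ be the compact spherical qc manifold of a torsion-free convex cocompact group $\Gamma\subset\Sp(n+1,1)$. Suppose that the Carnot--Carath\'eodory Hausdorff dimension of $\Lambda(\Gamma)$ lies in $[4n+1,4n+2]$. Then this dimension is $4n+2$, the set $\Lambda(\Gamma)$ is the boundary $S^{4n-1}$ of a quaternionic hyperplane, and $\Omega(\Gamma)/\Gamma$ is an $S^3$-bundle over a compact quaternionic hyperbolic manifold of real dimension $4n$.
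\end{cor}
\begin{proof}
The Hausdorff dimension equals $\delta(\Gamma)$ \cite{C1}. By Theorems \ref{gap} and \ref{rigid}, $\Gamma$ is a lattice in the stabilizer of a hyperplane $Y$. So $\Lambda(\Gamma)=\partial Y$, and the convex core $\Gamma\backslash Y$ is compact. Taking endpoints of normal rays identifies the unit normal bundle of $Y$ equivariantly with $\Omega(\Gamma)=S^{4n+3}\setminus\partial Y$.
\end{proof}

\begin{rem}
For a lattice in the stabilizer of $Y$, an eigensection as in Theorem \ref{gap} is $(\cosh r)^{-4m}(P-\frac1m{\rm id})$. Here $r$ is the distance to $Y$, and $P$ is the orthogonal projection onto the quaternionic line through $\nabla r$. We do not know whether every group of infinite covolume with $\delta>4n+2$ contains such a lattice.
\end{rem}

\appendix
\section{The operators $\partial_\pm$}
We prove Lemma \ref{ops} and formula (\ref{cas}). Let $e_A$ ($A=\pm1,\dots,\pm m$) and $e_a$ ($a=\pm$) be unitary symplectic bases of $E$ and $H$. For an index $i$ of either kind, let $\bar i$ be the opposite index and $\varepsilon_i$ its sign. In terms of matrix units, $\mathfrak g\otimes\mathbb C=\mathfrak{sp}(E\oplus H)$ is spanned by
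$$F_{ij}=E_{ij}-\varepsilon_i\varepsilon_jE_{\bar j\bar i}=-\varepsilon_i\varepsilon_jF_{\bar j\bar i},$$
and
\begin{equation}\label{br}
[F_{ij},F_{kl}]=\delta_{jk}F_{il}-\delta_{il}F_{kj}-\varepsilon_i\varepsilon_j(\delta_{\bar ik}F_{\bar jl}-\delta_{\bar jl}F_{k\bar i}).
\end{equation}
In a unitary representation, $F_{AB}^*=F_{BA}$, $F_{ab}^*=F_{ba}$ and $F_{aA}^*=-F_{Aa}$. The weight operator is $w=F_{++}$, and $N=\frac12F_{-+}$. Put
$$\mathcal L=-2\sum_{A,a}F_{Aa}F_{aA},\qquad\CC=-\sum_{i,j}F_{ij}F_{ji}=\mathcal L-\sum_{A,B}F_{AB}F_{BA}-\sum_{a,b}F_{ab}F_{ba}.$$
The last two sums act on $\Lambda^p_0E$ and $S^jH$ by $2p(2m+2-p)$ and $2j(j+2)$. On sections of homogeneous bundles, $\mathcal L$ is a fixed multiple of $\nabla^*\nabla$. On $E\otimes H$ we get $\mathcal L-\CC=4m+8=-{\rm Ric}$, so Bochner's formula for gradients shows that the multiple is $1$. This proves (\ref{cas}).

Write $e_A$ also for exterior multiplication, and $\iota_A$ for its adjoint. Define
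$$\partial_a=\sqrt2\sum_AF_{aA}\otimes e_A,\qquad\text{so that}\qquad\partial_a^*=-\sqrt2\sum_AF_{Aa}\otimes\iota_A.$$
By (\ref{br}), these operators commute with $\Sp(m)$ and transform under $\Sp(1)$ as stated.

(i) Since $[F_{+A},F_{B+}]=\delta_{AB}w-F_{BA}$, on $\mathcal A^p$ we have
$$\partial_+\partial_+^*+\partial_+^*\partial_+=-2\sum_AF_{A+}F_{+A}-2pw+2\sum_{A,B}F_{BA}\otimes e_A\iota_B.$$
We have $\sum_AF_{A-}F_{-A}=\sum_AF_{+A}F_{A+}=\sum_AF_{A+}F_{+A}+2mw$. So the first term is $\frac12\mathcal L+2mw$. On $\Sp(m)$-invariant elements, $F_{BA}\otimes1=-1\otimes F_{BA}$. So the last term is $-1\otimes\sum F_{AB}F_{BA}$, which is $-2p(2m+2-p)$ on primitive forms. Substituting $\mathcal L=C+2p(2m+2-p)+2j(j+2)$ gives (i) for $\partial_+$. The Weyl element of $\Sp(1)$ exchanges the two cases.

(ii) By (\ref{br}), $[F_{aA},F_{bB}]=-\varepsilon_a\varepsilon_A(\delta_{\bar ab}F_{\bar AB}-\delta_{\bar AB}F_{b\bar a})$, and $\varepsilon_AF_{\bar AB}$ is symmetric in $A,B$. Hence $\partial_a\partial_b+\partial_b\partial_a$ is a multiple of $F_{b\bar a}\otimes(\omega\wedge)$, where $\omega=\frac12\sum\varepsilon_Ae_A\wedge e_{\bar A}$. Next, $[F_{+A},F_{B-}]=\delta_{AB}F_{+-}$ and
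$$\sum_AF_{A-}F_{+A}=\frac12\sum_A\varepsilon_A[F_{+\bar A},F_{+A}]=-mF_{+-}.$$
So $\partial_+\partial_-^*+\partial_-^*\partial_+=2(m-p)F_{+-}$ on $\mathcal A^p$. The adjoints of these two anticommutators annihilate $\Sp(1)$-invariant elements.

(iii) This follows from $[\omega^*,e_A]=\varepsilon_A\iota_{\bar A}$ and $\varepsilon_AF_{aA}=-\varepsilon_aF_{\bar A\bar a}$. \qed

\end{document}
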